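\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\cP}{{\mathscr P}}
\newcommand{\cG}{{\mathscr G}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cU}{{\mathscr U}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\otp}{{\rm otp}}
\newcommand{\spl}{{\rm spl}}
\newcommand{\tp}{{\rm tp}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\rest}{{\restriction}}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}

\begin{document}

\title{Dowker spaces and Morita's first conjecture in ZF}
\author{Claude}
\date{Autonomous unpublished manuscript}
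\subjclass[2020]{Primary 03E25, 54D15; Secondary 03E45, 54B10, 54D20}
\keywords{set theory, axiom of choice, Dowker space, normality of products, black box, ordinal definability}

\begin{abstract}
We prove in ZF that there is a Dowker space, that is, a normal Hausdorff
space whose product with $[0,1]$ is not normal. No form of choice is used,
and no uncountable regular cardinal is needed. The space is explicitly
defined and hereditarily normal, and the separating open sets are given by
a formula. We also prove Morita's first conjecture in ZF: for every
non-discrete $T_1$ space $Y$ there is a hereditarily normal Hausdorff space
$X$ such that $X\times Y$ is not normal. The main tool is a disjoint
refinement theorem for ordinal definable families, from which we derive a
choiceless black box.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}
\medskip

\noindent\S0\quad Introduction
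\begin{quote}
[In \S(0A) we give the background and the results. In \S(0B) we fix a
strong limit cardinal $\lambda$ of cofinality $\omega$ and our conventions
on definability.]
\end{quote}

\noindent\S1\quad Disjoint refinements
\begin{quote}
[A set is wild if it belongs to no small definable family. Given $\lambda$
definable families of finite sets of wild sets, we find pairwise disjoint
definable sets, each including a member of the corresponding family.
In \S(1A) we treat fewer than $\lambda$ families, and in \S(1B) the general
case.]
\end{quote}

\noindent\S2\quad The black box
\begin{quote}
[We attach explicit ``neighborhoods'' to the points of a set $Z$. For every
coloring of $Z$ with few colors, some point accumulates to its own color.]
\end{quote}

\noindent\S3\quad Normality of products
\begin{quote}
[In \S(3A) we construct the Dowker space, and in \S(3B) we prove Morita's
conjecture.]
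\end{quote}

\section{Introduction}

\subsection{Background and results}\

Is the axiom of choice responsible for the bad behavior of normality in
products? We consider two classical test problems.

Dowker \cite{Do} proved that a normal space $X$ is countably paracompact
iff $X\times[0,1]$ is normal, and asked whether every normal Hausdorff
space has these properties. A counterexample is called a Dowker space.
Twenty years later Rudin \cite{Ru71} constructed one in ZFC. Watson
\cite{Wa} obtained a hereditarily normal one from a large cardinal, and
Balogh \cite{Ba} did so in ZFC, on the continuum. Kojman and Shelah
\cite{KS} found an example of size $\aleph_{\omega+1}$. Recent ZFC examples
include those of Kojman \cite{Ko} and one of size $\aleph_2$ by Carvalho
and Rodrigues \cite{CR}.

Morita \cite{Mo} asked the more general question whether a space whose
product with every normal space is normal has to be discrete. In ZFC the
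answer is yes, by Atsuji \cite{At} together with Rudin's $\kappa$-Dowker
spaces \cite{Ru78}; see also \cite{CPR}.

Both questions were asked with choice taken for granted, and all these
solutions use it. Normality without choice has been studied, for example in
\cite{vD} and \cite{GT}, but we know of no earlier answer to either question
in ZF. The points of Rudin's space are sequences of ordinals of uncountable
cofinality, and in Gitik's model \cite{Gi} there are no such ordinals.
Balogh's proof uses well orderings, a simultaneous choice of a basic
neighborhood for every point, and countable elementary submodels. Nor can we
just import a space from $\mathbf L$, since the universe has new closed sets
and new sequences of open sets.

We answer both questions in ZF. Normality is obtained in the following
strong form.

\begin{definition}\label{z1}
1) Subsets $H_0,H_1$ of a space are \emph{separated} when each is disjoint
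from the closure of the other.

\noindent
2) A space is \emph{effectively $T_5$} when it is $T_1$ and there is a
function assigning to every separated pair $(H_0,H_1)$ a pair of disjoint
open sets $U_0\supseteq H_0$, $U_1\supseteq H_1$.
\end{definition}

Such a space is Hausdorff and hereditarily normal. It also satisfies
Urysohn's lemma, because the function in (2) makes all the choices in the
usual proof.

\begin{theorem}[ZF]\label{A}
There is a space $X$, definable without parameters, such that:
\begin{enumerate}
\item[(a)] $X$ is effectively $T_5$, and is the union of an
$\omega$-sequence of discrete subspaces;
\item[(b)] some countable open cover of $X$ has no point-finite open
refinement, so $X$ is not countably paracompact;
\item[(c)] $X\times[0,1]$ and $X\times(\omega+1)$ are not normal.
\end{enumerate}
\end{theorem}

\begin{theorem}[ZF]\label{B}
A $T_1$ space $Y$ is discrete iff $X\times Y$ is normal for every
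effectively $T_5$ space $X$.
\end{theorem}

Here is the plan. The space is $Z\times\omega$, and a neighborhood of a point
is determined on the next lower level by finitely many subsets of $Z$.
Normality is then easy. The work is to find one point which obeys many
neighborhoods at once. With choice, one selects the neighborhoods and arranges
that the finite families determining them are disjoint outside a common
root. We cannot select them, so we keep the whole set of candidates.

The subsets which occur are of two kinds. Some belong to a small definable
family, and we treat such a family as a single object. For the others we
prove a disjoint refinement theorem, Theorem \ref{ref}, which is the main
new ingredient. The only properties of the real cardinals that it exploits
are pigeonhole principles: a long enough sequence of subsets of $\nu$ has a
repetition, and a countable set of ordinals has order type $<\omega_1$.

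Several parts of the proof come from earlier work. The topology on
$Z\times\omega$, the reduction to a coloring property, and the division
into a root and disjoint petals in \S2 follow Balogh \cite{Ba}, whose work
builds on Rudin \cite{Ru84} and Watson \cite{Wa}. Claim \ref{bv} is the
refinement argument of Balcar and Vojt\'a\v{s} \cite{BV}, carried out
definably. We use two devices found in Shelah \cite[\S(0B), \S(3B)]{Sh}:
strong limits defined through surjections, and indexing a black box by all
possible guesses, so that in ZF no enumeration of them is needed. The space
in \S(3B) is Bing's Example G \cite{Bi}, and the counting argument there is
the standard one for Cantor cubes.

Our space has the cardinality of $\cP(\cP(\lambda))$, where under choice
$\lambda=\beth_\omega$. We do not settle the following.

\begin{question}
1) Does ZF prove that there is a well orderable Dowker space? One of the
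cardinality of the continuum?

\noindent
2) Does ZF prove that there is a collectionwise normal Dowker space?
\end{question}

\subsection{Preliminaries}\

We work in ZF throughout. A cardinal is an initial ordinal.

\begin{definition}
For a non-empty set $A$, let $\Theta(A)$ be the least non-zero ordinal onto
which $A$ cannot be mapped.
\end{definition}

So $\Theta(A)$ is a cardinal. If $\gamma\ge\Theta(A)$, then no subset of $A$
maps onto $\gamma$, and in particular $\gamma$ does not inject into $A$.

\begin{hypothesis}\label{lam}
$\lambda_0\ge\omega_1$ is a cardinal,
$\lambda_{n+1}=\Theta(\cP(\cP(\lambda_n)))$, and
$\lambda=\sup_{n<\omega}\lambda_n$.
\end{hypothesis}

The $\lambda_n$ are strictly increasing cardinals. Hence the ordinals below
$\lambda$ are closed under ordinal sums and products, and for $\mu<\lambda$
we have $\mu^+<\lambda$ and
$\Theta(\cP(\mu))\le\Theta(\cP(\cP(\mu)))<\lambda$.

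\begin{convention}\label{od}
In \S1 and in the proof of Theorem \ref{bb} a set $f$ is fixed.

\noindent
1) \emph{Definable} means definable in the universe from ordinals and the
single parameter $f$. We use the standard ZF facts on ordinal definability
(see \cite[Ch.~13]{Je}). The class of definable sets, and a well ordering of
it, are given by formulas with parameter $f$. Any set which is uniquely
characterized by a formula with definable parameters is definable.
The members of a definable set need not be definable.

\noindent
2) \emph{First} refers to this well ordering. A recursion which at each step
takes the first object satisfying a definable demand produces a definable
sequence.

\noindent
3) $\|a\|\le\mu$ means that there is a definable injection of $a$ into the
ordinal $\mu$. In this case $a$ and all its members are definable.
$\|a\|<\lambda$ means that $\|a\|\le\mu$ for some $\mu<\lambda$.
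\end{convention}

\begin{observation}\label{norm}
Let $\mu$ be an infinite ordinal.

\noindent
1) If $\langle a_i:i\in I\rangle$ is definable, $\|I\|\le\mu$ and
$\|a_i\|\le\mu$ for all $i$, then $\|\bigcup_i a_i\|\le\mu$.

\noindent
2) If $\|a\|\le\mu$, then the same bound holds for the set of finite
sequences from $a$ and for the set of finite subsets of $a$.

\noindent
3) If $a$ is a definable set of definable sets and $\lambda$ does not inject
into $a$, then $\|a\|<\lambda$.
\end{observation}

\begin{proof}
For (1) and (2) use the first injection of each set into $\mu$, and a
constructible bijection between ${}^{<\omega}\mu$ and $\mu$. For (3) list
$a$ in the well ordering of \ref{od}.
\end{proof}

\section{Disjoint refinements}

\begin{hypothesis}
$W$ is a definable set of definable sets, well ordered as in \ref{od}, and
$\Omega=\cP(W)$ is its full power set.
\end{hypothesis}

\subsection{Fewer than $\lambda$ families}\

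\begin{definition}\label{thin}
1) For $A\ne B$ in $\Omega$, let $\Delta(A,B)$ be the first member of their
symmetric difference. For $P\subseteq\Omega$ let
$\spl(P)=\{\Delta(A,B):A\ne B\text{ in }P\}$.

\noindent
2) $P\subseteq\Omega$ is \emph{thin} when it injects into $\cP(\mu)$ for some
$\mu<\lambda$.

\noindent
3) $A\in\Omega$ is \emph{tame} when it belongs to a definable thin set, and
\emph{wild} otherwise.

\noindent
4) Call two tame sets equivalent when the first definable thin set
containing one of them is also the first containing the other. The
equivalence classes are called \emph{cells}.
\end{definition}

So the cells are pairwise disjoint, each is definable and thin, and the set
of cells is definable.

\begin{observation}\label{spl}
1) The map $A\mapsto A\cap\spl(P)$ is one-to-one on $P$.

\noindent
2) $P$ is thin iff $\otp(\spl(P))<\lambda$.

\noindent
3) The union of two thin sets is thin. If $P$ is thin, then $\lambda$ does
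not inject into $\cP(P)$.
\end{observation}

\begin{proof}
Part (1) is immediate, and gives the ``if'' direction of (2). Suppose that
$P$ injects into $\cP(\mu)$, where $\mu<\lambda$. Then $\spl(P)$ is an image
of a subset of $P\times P$, hence of a subset of $\cP(\mu+\mu)$, so its order
type is below $\Theta(\cP(\mu+\mu))<\lambda$. Also $\cP(P)$ injects into
$\cP(\cP(\mu))$, and a union of two such sets $P$ injects into $\cP(\mu+1)$.
\end{proof}

\begin{definition}\label{loc}
1) A set $K\subseteq W$ \emph{supports} $C\subseteq\Omega$ when
$A\in C\Leftrightarrow A\cap K\in C$ for every $A\in\Omega$.

\noindent
2) $C\subseteq\Omega$ is \emph{local} when it is definable and is supported
by some $K$ with $\|K\|\le\lambda$.

\noindent
3) A \emph{wild system} is a definable sequence
$\langle\cG_i:i\in I\rangle$ such that $\|I\|\le\lambda$ and each $\cG_i$ is
a non-empty family of finite sets of wild sets.

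\noindent
4) A \emph{refinement} of this system is a definable sequence
$\langle C_i:i\in I\rangle$ of pairwise disjoint local sets such that for
every $i\in I$ some $G\in\cG_i$ satisfies $G\subseteq C_i$.
\end{definition}

A superset of a support is a support. By \ref{norm}(1), a definable sequence
of local sets indexed by $I$, with $\|I\|\le\lambda$, has a common support
$K$ with $\|K\|\le\lambda$. So its union is local. Boolean combinations of
local sets are local too.

\begin{claim}\label{wide}
If $P\subseteq\Omega$ is definable and not thin, and
$\omega\le\nu<\lambda$, then there is a definable sequence
$\langle C_i:i<\nu\rangle$ of pairwise disjoint local sets, each meeting $P$.
\end{claim}

\begin{proof}
By \ref{spl}(2) we can let $K$ be the initial segment of $\spl(P)$ of order
type $\lambda$. Then $\|K\|\le\lambda$. Let $Q=\{A\cap K:A\in P\}$. As
$\spl(Q)=K$, the set $Q$ is not thin.

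For $A\in Q$, let $\langle s_A(i):i<o_A\rangle$ list the set
\[
S_A=\{\Delta(A,B):B\in Q\setminus\{A\}\}
\]
in increasing order. Define $b_A:o_A\to2$ by $b_A(i)=1$ iff $s_A(i)\in A$.
\begin{enumerate}
\item[$(*)_1$] If $A\ne B$ are in $Q$ and $\Delta(A,B)=s_A(i)$, then $i<o_B$,
$b_B\rest i=b_A\rest i$ and $b_B(i)\ne b_A(i)$.
\end{enumerate}
[Why? The sets $A,B$ agree below $\delta=s_A(i)$. So for $\varepsilon$ below
$\delta$, a member of $Q$ first differs from $A$ at $\varepsilon$ iff it first
differs from $B$ at $\varepsilon$. Thus $S_A$ and $S_B$ agree below $\delta$,
and $\delta$ belongs to both.]

Let $\sigma=\Theta(\cP(\nu))$. The ordinal product $\nu\cdot\sigma$ is below
$\lambda$.
\begin{enumerate}
\item[$(*)_2$] There are $A_*\in Q$ and $\zeta<\eta<\sigma$ such that
$o_{A_*}\ge\nu\cdot\sigma$ and
$b_{A_*}(\nu\cdot\zeta+i)=b_{A_*}(\nu\cdot\eta+i)$ for all $i<\nu$.
\end{enumerate}
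[Why? By $(*)_1$ the map $A\mapsto b_A$ is one-to-one. If always
$o_A<\nu\cdot\sigma$, it injects $Q$ into $\cP((\nu\cdot\sigma)\times2)$, and
$Q$ is thin. So some $A_*$ has $o_{A_*}\ge\nu\cdot\sigma$. As $\sigma$ does
not inject into $\cP(\nu)$, two of the first $\sigma$ blocks of length $\nu$
in $b_{A_*}$ are equal.]

For $i<\nu$ let $Q_i$ be the set of $B\in Q$ such that
$\nu\cdot\eta+i<o_B$ and $i$ is the least ordinal with
$b_B(\nu\cdot\zeta+i)\ne b_B(\nu\cdot\eta+i)$. These sets are pairwise
disjoint. Their definition mentions $\zeta,\eta$ but not $A_*$, so
$\langle Q_i:i<\nu\rangle$ is definable.

Given $i<\nu$, take $B\in Q$ with
$\Delta(A_*,B)=s_{A_*}(\nu\cdot\eta+i)$. By $(*)_1$ and $(*)_2$ we have
$B\in Q_i$. Hence the sets $C_i=\{A\in\Omega:A\cap K\in Q_i\}$ are as
required.
\end{proof}

\begin{claim}\label{bv}
Assume that $\|I\|<\lambda$ and $\langle P_i:i\in I\rangle$ is a definable
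sequence of non-empty sets of wild sets. Then there is a definable sequence
$\langle C_i:i\in I\rangle$ of pairwise disjoint local sets with
$C_i\cap P_i\ne\emptyset$ for all $i$.
\end{claim}

\begin{proof}
We may assume $I\subseteq\mu$, where $\omega\le\mu<\lambda$. Let
$\nu=\mu^+$. In this proof call $a$ \emph{small} when $\|a\|\le\mu$; so $\nu$
is not small.

Each $P_i$ is definable and has a wild member, so it is not thin. Let
$\langle C_{i,\gamma}:\gamma<\nu\rangle$ be the first sequence given by
\ref{wide} for $P_i$. Let $K$, with $\|K\|\le\lambda$, support all the
$C_{i,\gamma}$. Put
\[
P'_i=\{A\in\Omega:A\cap K=B\cap K\text{ for some }B\in P_i\},
\qquad D_{i,\gamma}=C_{i,\gamma}\cap P'_i.
\]
Each $D_{i,\gamma}$ is supported by $K$ and meets $P_i$. A set supported by
$K$ meets $P_i$ iff it meets $P'_i$.

We go through $I$ in increasing order, introducing and discarding members of
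$I\times\nu$. At step $i$, let $M_i$ be the set of pairs $a$ which were
introduced earlier, have not been discarded earlier, and satisfy
$D_a\cap P'_i\ne\emptyset$. If $M_i$ is small, we discard its members and
introduce all members of $\{i\}\times\nu$. Otherwise we do nothing. Let $J$
be the set of pairs which are introduced and never discarded. The process is
definable, so by \ref{norm}(1) the set of all discarded pairs is small.
\begin{enumerate}
\item[$(*)_1$] The sets $D_a$ for $a\in J$ are pairwise disjoint.
\end{enumerate}
[Why? This is clear for two pairs with the same first coordinate. If
$(j,\gamma),(i,\gamma')\in J$ and $j<i$, then $M_i$ was discarded, so
$(j,\gamma)\notin M_i$. Thus $D_{j,\gamma}$ is disjoint from
$P'_i\supseteq D_{i,\gamma'}$.]
\begin{enumerate}
\item[$(*)_2$] For $i\in I$ the set
$J_i=\{a\in J:D_a\cap P_i\ne\emptyset\}$ is not small.
\end{enumerate}
[Why? If $M_i$ is small, $J_i$ contains every member of $\{i\}\times\nu$ which
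is never discarded. Otherwise it contains every member of $M_i$ which is
never discarded.]

By recursion on $i\in I$ let $a_i$ be the first member of
$J_i\setminus\{a_j:j\in I\cap i\}$, and let $C_i=D_{a_i}$.
\end{proof}

\begin{claim}\label{bdd}
A wild system $\langle\cG_i:i\in I\rangle$ has a refinement when:
\begin{enumerate}
\item[(a)] $\|I\|<\lambda$;
\item[(b)] for some $k<\omega$, every member of every $\cG_i$ has at most $k$
elements.
\end{enumerate}
\end{claim}

\begin{proof}
If $\emptyset\in\cG_i$ we can let $C_i=\emptyset$, so assume that this never
happens. Again assume $I\subseteq\mu$, where $\omega\le\mu<\lambda$, and let
$J=I\times\mu^+$. Then $\|J\|<\lambda$. For $a=(i,\gamma)\in J$ let
$\cU^0_a$ be the set of sequences $\bar A=\langle A_j:j<k\rangle$, possibly
with repetitions, whose range belongs to $\cG_i$.

For $j=0,\dots,k-1$ in turn, apply \ref{bv} to the sets
$\{A_j:\bar A\in\cU^j_a\}$, $a\in J$, to get $\langle C^j_a:a\in J\rangle$,
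and let
\[
\cU^{j+1}_a=\{\bar A\in\cU^j_a:A_j\in C^j_a\}.
\]
These sets are non-empty. For $A\in\Omega$ let
$H(A)=\{(j,a):A\in C^j_a\}$. This is a partial function from $k$ to $J$, so it
is definable even if $A$ is not. For $a\in J$ let $v_a$ be the first set of
the form $\{H(A_j):j<k\}$ with $\bar A\in\cU^k_a$.
\begin{enumerate}
\item[$(*)$] Any $w$ belongs to $v_a$ for at most $k$ values of $a$.
\end{enumerate}
[Why? If $w\in v_a$, then $a$ is in the range of $w$.]

By recursion on $i\in I$, let $\gamma_i<\mu^+$ be least such that
$v_{(i,\gamma_i)}$ is disjoint from $v_{(i',\gamma_{i'})}$ for all
$i'\in I\cap i$. It exists because, by $(*)$ and \ref{norm}(1), the set of
excluded ordinals injects into $\mu$. Let
\[
C_i=\{A\in\Omega:H(A)\in v_{(i,\gamma_i)}\}.
\]
These sets are pairwise disjoint, and a common support of the $C^j_a$ supports
them. The range of any $\bar A\in\cU^k_{(i,\gamma_i)}$ which yields
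$v_{(i,\gamma_i)}$ is a member of $\cG_i$ included in $C_i$.
\end{proof}

\subsection{The refinement theorem}\

We now remove both restrictions in \ref{bdd}. The families are served in
$\omega$ rounds, and each round has to leave room for all later ones.

\begin{theorem}\label{ref}
Every wild system has a refinement.
\end{theorem}

\begin{proof}
Let the system be $\langle\cG_i:i\in I\rangle$. We may assume
$I\subseteq\lambda$. Keeping only the members of $\cG_i$ of least size, we
may also assume that they all have the same size $k_i$. Let $I_n$ be the set
of $i\in I$ for which $n$ is least such that $i<\lambda_n$ and $k_i\le n$. The
sets $I_n$ partition $I$.

By recursion on $n$ we choose pairwise disjoint local sets $E_n$, always
taking the first possible one, so that with
\[
\cG^n_i=\{G\in\cG_i:G\cap E_\ell=\emptyset\text{ for all }\ell<n\}
\]
we have:
\begin{enumerate}
\item[$\boxplus_n$] (a) if $i\in I_n$, then some member of $\cG_i$ is
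included in $E_n$;
\item[] (b) if $m>n$ and $i\in I_m$, then $\cG^{n+1}_i\ne\emptyset$.
\end{enumerate}

Suppose that $E_\ell$ has been chosen for $\ell<n$. Then
$\cG^n_i\ne\emptyset$ whenever $m\ge n$ and $i\in I_m$. Let
$\nu=\lambda_{n+1}$. For $m>n$ consider the wild system indexed by
$I_m\times\nu$ whose term at $(i,\gamma)$ is $\cG^n_i$. By \ref{bdd} it has a
refinement; let $\langle C^m_{i,\gamma}:(i,\gamma)\in I_m\times\nu\rangle$ be
the first one. For $\gamma<\nu$ define the local set
\[
B_\gamma=\bigcup\{C^m_{i,\gamma}:m>n,\ i\in I_m\}.
\]
For $i\in I_n$ let
\[
u_i=\{\gamma<\nu:\text{every }G\in\cG^n_i\text{ meets }B_\gamma\}.
\]
\begin{enumerate}
\item[$(*)_1$] $\otp(u_i)<\omega_1$ for every $i\in I_n$.
\end{enumerate}
[Why? Fix $i$ and one $G\in\cG^n_i$. For each $A\in G$ and $m>n$ there is at
most one pair $(j,\gamma)$ with $A\in C^m_{j,\gamma}$. So $u_i$ is included in
the range of a partial function on the countable set $G\times\omega$.]
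\begin{enumerate}
\item[$(*)_2$] Some $\gamma<\nu$ belongs to no $u_i$, $i\in I_n$.
\end{enumerate}
[Why? Send $(i,\xi)$ to the $\xi$-th member of $u_i$. By $(*)_1$, and as
$\omega_1\le\lambda_n$, this maps a subset of $\lambda_n\times\lambda_n$ onto
$\bigcup_iu_i$. But $\nu$ is a cardinal above $\lambda_n$.]

For such a $\gamma$, the set
$\Omega\setminus(B_\gamma\cup\bigcup_{\ell<n}E_\ell)$ can serve as $E_n$.
Clause (a) holds because $\gamma\notin u_i$. For clause (b), if $m>n$ and
$i\in I_m$, then some $G\in\cG^n_i$ is included in
$C^m_{i,\gamma}\subseteq B_\gamma$, and this $G$ is disjoint from $E_n$. So the
recursion can be carried out, and $\langle E_n:n<\omega\rangle$ is definable.

For each $n$, by $\boxplus_n$(a) and \ref{bdd}, the wild system
$\langle\{G\in\cG_i:G\subseteq E_n\}:i\in I_n\rangle$ has a refinement. Let
$\langle C'_i:i\in I_n\rangle$ be the first one, and put $C_i=C'_i\cap E_n$
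for $i\in I_n$. Then $\langle C_i:i\in I\rangle$ is a refinement of the
given system.
\end{proof}

\section{The black box}

Each point of the set $Z$ below names $\lambda$ points of $Z$. It also carries
a rule, which reacts to a set $A\subseteq Z$ according to which of the named
points lie in $A$.

\begin{definition}\label{Z}
1) Let $Z$ be the set of all functions from ${}^{<\omega}\lambda$ to the set
of pairs $(e,\rho)$, where $e\subseteq\lambda$ and
$\rho:\cP(\lambda)\to\{0,1,*\}$. (The symbol $*$ may be taken to be $2$.)

\noindent
2) For $\beta\in Z$ let $(e_\beta,\rho_\beta)=\beta(\langle\rangle)$. For
$i<\lambda$ define $\beta_i\in Z$ by
$\beta_i(s)=\beta(\langle i\rangle{}^\frown s)$.

\noindent
3) For $A\subseteq Z$ let $d(A)$ be the set of $\beta\in Z$ such that the
value $\rho_\beta(\{i<\lambda:\beta_i\in A\})$ is $1$, or this value is $*$
and $\beta\in A$.

\noindent
4) For $\alpha\in Z$, finite $g\subseteq\cP(Z)$ and finite $h\subseteq Z$, let
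\[
N(\alpha,g,h)=\{\beta\in Z\setminus h:
(\forall A\in g)(\beta\in d(A)\Leftrightarrow\alpha\in A)\}.
\]
\end{definition}

Note that for every pair $(e,\rho)$ as in (1) and every sequence
$\langle z_i:i<\lambda\rangle$ from $Z$, there is exactly one $\beta\in Z$ with
$(e_\beta,\rho_\beta)=(e,\rho)$ and $\beta_i=z_i$ for all $i$.

\begin{theorem}\label{bb}
If (A) then (B), where:
\begin{enumerate}
\item[(A)] $f:Z\to\Gamma$, and $\lambda$ does not inject into the set
$\Gamma$;
\item[(B)] there is $\alpha\in Z$ such that every set $N(\alpha,g,h)$
contains a point $\beta$ with $f(\beta)=f(\alpha)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Say that $(g,h)$ \emph{isolates} $\alpha$ when no $\beta\in N(\alpha,g,h)$ has
$f(\beta)=f(\alpha)$. Toward a contradiction, assume that every $\alpha\in Z$
is isolated by some pair. We use \ref{od} with the parameter $f$, and \S1 with
$W$ the set of definable members of $Z$. Clearly $W\ne\emptyset$.

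\medskip
\noindent\underline{Stage A}: Shadows and types.

The \emph{shadow} of $(g,h)$ is the pair $(\ga,h\cap W)$, where $\ga$ is the
set of cells which contain $A\cap W$ for some $A\in g$. It consists of two
finite sets of definable objects, so it is definable. For $\alpha\in W$ let
$(\ga_\alpha,h_\alpha)$ be the first shadow of a pair isolating $\alpha$, and
let
\[
\cN_\alpha=\{g:\text{some pair }(g,h)\text{ with shadow }
(\ga_\alpha,h_\alpha)\text{ isolates }\alpha\}.
\]
Each $\cN_\alpha$ is non-empty, and
$\langle(\ga_\alpha,h_\alpha,\cN_\alpha):\alpha\in W\rangle$ is definable.

For a cell $c$ and $\alpha\in W$ let $c[\alpha]=\{B\in c:\alpha\in B\}$. A
\emph{type with root $r$} is an object of the form
\[
\tp(\alpha,r)=\bigl(f(\alpha),\,r,\,\langle c[\alpha]:c\in r\rangle\bigr),
\qquad\text{where }\alpha\in W,\ r\subseteq\ga_\alpha.
\]
Every type $t$ is definable. Write $r_t$ for its root, and let
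\[
W_t=\{\alpha\in W:r_t\subseteq\ga_\alpha\text{ and }\tp(\alpha,r_t)=t\}.
\]
\begin{enumerate}
\item[$(*)_1$] If $R$ is a set of cells and $\|R\|\le\lambda$, then
$\|\{t:r_t\subseteq R\}\|\le\lambda$.
\end{enumerate}
[Why? By (A) and \ref{norm}(3), $\|\{f(\alpha):\alpha\in W\}\|<\lambda$. By
\ref{spl}(3) and \ref{norm}(3), $\|\{c[\alpha]:\alpha\in W\}\|<\lambda$ for
every cell $c$. Now use \ref{norm}(1),(2).]

\medskip
\noindent\underline{Stage B}: The root and the petals.

Call a type $t$ \emph{blocked} when there is a set $Q$ of cells with
$\|Q\|\le\lambda$ which meets $\ga_\alpha\setminus r_t$ for every
$\alpha\in W_t$. In this case let $Q_t$ be the first such set. Define
\[
R_0=\emptyset,\qquad
R_{n+1}=R_n\cup\bigcup\{Q_t:t\text{ is blocked},\ r_t\subseteq R_n\},\qquad
R=\bigcup_nR_n.
\]
Let $T$ be the set of types $t$ which are not blocked and have
$r_t\subseteq R$. By $(*)_1$ and \ref{norm}(1), $\|R\|\le\lambda$ and
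$\|T\|\le\lambda$.
\begin{enumerate}
\item[$(*)_2$] For every $\beta\in W$ the type $t=\tp(\beta,\ga_\beta\cap R)$
belongs to $T$.
\end{enumerate}
[Why? The finite set $r_t$ is included in some $R_n$. If $t$ were blocked, we
would have $Q_t\subseteq R$. But $\beta\in W_t$, and $\ga_\beta\setminus r_t$
is disjoint from $R$.]
\begin{enumerate}
\item[$(*)_3$] There is a definable sequence $\langle\alpha_t:t\in T\rangle$
with $\alpha_t\in W_t$, such that the \emph{petals}
$p_t=\ga_{\alpha_t}\setminus r_t$ are pairwise disjoint and disjoint from $R$.
\end{enumerate}
[Why? Use recursion along the well ordering of $T$. At step $t$, the union $Q$
of $R$ and the earlier petals has $\|Q\|\le\lambda$. As $t$ is not blocked,
there is $\alpha\in W_t$ such that $\ga_\alpha\setminus r_t$ is disjoint from
$Q$. Let $\alpha_t$ be the first one.]

Let $R^+=R\cup\bigcup_{t\in T}p_t$. Let $P_*\subseteq\Omega$ be the union of
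the cells in $R^+$, and let $K_0=\spl(P_*)$.
\begin{enumerate}
\item[$(*)_4$] $\|K_0\|\le\lambda$, and $B\mapsto B\cap K_0$ is one-to-one on
$P_*$.
\end{enumerate}
[Why? We have $K_0=\bigcup\{\spl(c\cup c'):c,c'\in R^+\}$ and
$\|R^+\|\le\lambda$. Apply \ref{spl} and \ref{norm}.]

\medskip
\noindent\underline{Stage C}: The wild sets.

For finite $g\subseteq\cP(Z)$ let $w(g)$ be the set of wild sets of the form
$A\cap W$ with $A\in g$. Say that a finite $u\subseteq W$ is \emph{good} for
$g$ when no member of $w(g)$ agrees on $K_0\cup u$ with a member of $P_*$.

Every $g$ has a good $u$. Indeed, by $(*)_4$ each $B\in w(g)$ agrees on $K_0$
with at most one $B'\in P_*$. Since $B'$ is tame, $B\ne B'$, and we put
$\Delta(B,B')$ into $u$.

For $t\in T$ let $u_t$ be the first finite set which is good for some member
of $\cN_{\alpha_t}$, and let
\[
\cG_t=\{w(g):g\in\cN_{\alpha_t}\text{ and }u_t\text{ is good for }g\}.
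\]
Then $\langle\cG_t:t\in T\rangle$ is a wild system. By Theorem \ref{ref} it has
a refinement $\langle C_t:t\in T\rangle$. Let $K_1$, with
$\|K_1\|\le\lambda$, support all the $C_t$, and let
\[
K=K_0\cup K_1\cup\bigcup_{t\in T}
\bigl(u_t\cup h_{\alpha_t}\cup\{\alpha_t\}\bigr).
\]
So $K\subseteq W$ and $\|K\|\le\lambda$. By $(*)_2$, $K\ne\emptyset$.

\medskip
\noindent\underline{Stage D}: The diagonal point.

For $t\in T$ and $x\subseteq K$, let $\chi_t(x)$ be $1$ if $\alpha_t\in x$ and
$0$ otherwise. Define $\rho:\cP(K)\to\{0,1,*\}$ as follows.
\begin{enumerate}
\item[(i)] If $x=B\cap K$ for some $B\in P_*$ whose cell is in $R$, then
$\rho(x)=*$.
\item[(ii)] If $x=B\cap K$ for some $B\in P_*$ whose cell is in $p_t$, then
$\rho(x)=\chi_t(x)$.
\item[(iii)] If $x$ is not of the form $B\cap K$ with $B\in P_*$, and
$x\in C_t$, then $\rho(x)=\chi_t(x)$.
\item[(iv)] In all other cases $\rho(x)=0$.
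\end{enumerate}
This is well defined by $(*)_3$, $(*)_4$ and the disjointness of the $C_t$,
and $\rho$ is definable.
\begin{enumerate}
\item[$(*)_5$] There is $\beta\in W\setminus K$ such that for every
$A\subseteq Z$: $\beta\in d(A)$ iff either $\rho(A\cap K)=1$, or
$\rho(A\cap K)=*$ and $\beta\in A$.
\end{enumerate}
[Why? Let $\langle z_i:i<\lambda\rangle$ be a definable sequence with range
$K$. Let $\beta\in Z$ be given by
\[
\beta_i=z_i,\qquad \rho_\beta(a)=\rho(\{z_i:i\in a\}),\qquad
e_\beta=\{i<\lambda:i\notin e_{z_i}\}.
\]
These data are definable, so $\beta\in W$. For every $i$ we have
$e_\beta\ne e_{z_i}$, so $\beta\notin K$. The rest is \ref{Z}(3).]

\medskip
\noindent\underline{Stage E}: The contradiction.

Take $\beta$ as in $(*)_5$ and let $t=\tp(\beta,\ga_\beta\cap R)$. By $(*)_2$,
$t\in T$. Let $\alpha=\alpha_t$. Both points are in $W_t$, so
$f(\alpha)=f(\beta)$, and $c[\alpha]=c[\beta]$ for $c\in r_t$.

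Take $g\in\cN_\alpha$ such that $u_t$ is good for $g$ and $w(g)\subseteq C_t$.
Take $h$ such that $(g,h)$ isolates $\alpha$ and has shadow
$(\ga_\alpha,h_\alpha)$. As $h\cap W=h_\alpha\subseteq K$, we have
$\beta\notin h$. We shall show that
$\beta\in d(A)\Leftrightarrow\alpha\in A$ for every $A\in g$. Let $B=A\cap W$,
so $B\cap K=A\cap K$. If $B$ is tame, its cell is in
$\ga_\alpha=r_t\cup p_t$. So there are three cases.

\smallskip
\noindent\underline{Case 1}: $B\in c\in r_t$.
By (i), $\rho(A\cap K)=*$. Hence
\[
\beta\in d(A)\Leftrightarrow\beta\in A\Leftrightarrow B\in c[\beta]
\Leftrightarrow B\in c[\alpha]\Leftrightarrow\alpha\in A.
\]

\noindent\underline{Case 2}: $B\in c\in p_t$.
By (ii), $\rho(A\cap K)=\chi_t(A\cap K)$. As $\alpha\in K$, this says that
$\beta\in d(A)$ iff $\alpha\in A$.

\smallskip
\noindent\underline{Case 3}: $B$ is wild.
As $u_t$ is good for $g$ and $K\supseteq K_0\cup u_t$, no member of $P_*$
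agrees with $B$ on $K$. As $B\in C_t$ and $K$ supports $C_t$, we have
$B\cap K\in C_t$. So (iii) applies, and we finish as in Case 2.

\smallskip
Thus $\beta\in N(\alpha,g,h)$ and $f(\beta)=f(\alpha)$, although $(g,h)$
isolates $\alpha$.
\end{proof}

\section{Normality of products}

\subsection{The Dowker space}\

\begin{definition}\label{X}
1) Let $X_\lambda=Z\times\omega$. Its $n$-th \emph{level} is
$L_n=Z\times\{n\}$. Let $L_{\le n}$, $L_{<n}$ and $L_{>n}$ be the
corresponding unions of levels.

\noindent
2) $U\subseteq X_\lambda$ is open when for every $(\alpha,n+1)\in U$ there
are $g,h$ with $N(\alpha,g,h)\times\{n\}\subseteq U$.
\end{definition}

This is a topology, because
$N(\alpha,g\cup g',h\cup h')=N(\alpha,g,h)\cap N(\alpha,g',h')$. The sets
$L_{\le n}$ are open. We write $\cl$ for closure.

\begin{claim}\label{normal}
$X_\lambda$ is effectively $T_5$, and each $L_n$ is a discrete subspace.
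\end{claim}

\begin{proof}
The complement of a point $(\beta,m)$ is open, as witnessed by $h=\{\beta\}$.
So the space is $T_1$. For $x\in L_n$ the set $L_{<n}\cup\{x\}$ is open, so
$L_n$ is discrete.

Let $d^j$ be the $j$-th iterate of $d$. For $A\subseteq Z$ and $n<\omega$ put
\[
V(A,n)=\bigcup_{m\le n}d^{\,n-m}(A)\times\{m\}.
\]
\begin{enumerate}
\item[$(*)_1$] Both $V(A,n)$ and $L_{\le n}\setminus V(A,n)$ are open.
\end{enumerate}
[Why? For any $B\subseteq Z$, the set $N(\alpha,\{B\},\emptyset)$ is $d(B)$ if
$\alpha\in B$, and is $Z\setminus d(B)$ otherwise.]
\begin{enumerate}
\item[$(*)_2$] $\cl(V(A,n))\subseteq L_{<n}\cup\cl(A\times\{n\})$.
\end{enumerate}
[Why? Let $O=X_\lambda\setminus\cl(A\times\{n\})$ and
$O'=(L_{\le n}\setminus V(A,n))\cup(O\cap L_{>n})$. Then $O'$ is disjoint from
$V(A,n)$ and includes $O\setminus L_{<n}$. It is open: at points of level
$\le n$ use $(*)_1$, and at points of level $>n$ use that $O$ is open and
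$O\setminus L_{<n}\subseteq O'$.]

Let $H_0,H_1$ be separated. For $\ell<2$ put
\[
V^\ell_n=V(\{\alpha:(\alpha,n)\in H_\ell\},n),\qquad
U_\ell=\bigcup_{n<\omega}\Bigl(V^\ell_n\setminus
\bigcup_{m\le n}\cl(V^{1-\ell}_m)\Bigr).
\]
The sets $U_0,U_1$ are open. They are disjoint, because for $m\le n$ the $n$-th
term of $U_\ell$ misses $V^{1-\ell}_m$. Let $x\in H_\ell\cap L_n$. Then
$x\in V^\ell_n$ and $x\notin\cl(H_{1-\ell})$, so by $(*)_2$ we have
$x\notin\cl(V^{1-\ell}_m)$ for $m\le n$. Hence $H_\ell\subseteq U_\ell$.
\end{proof}

\begin{claim}\label{common}
If (A) then (B), where:
\begin{enumerate}
\item[(A)] (a) $S$ is a set, and $\lambda$ does not inject into
$\cP(S)\times\omega$;
\item[] (b) $\langle O_y:y\in S\rangle$ is a family of open subsets of
$X_\lambda$;
\item[] (c) each $O_y$ includes some level;
\item[(B)] some point of $L_0$ belongs to $O_y$ for every $y\in S$.
\end{enumerate}
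\end{claim}

\begin{proof}
For $B\subseteq Z$ let $B^{(0)}=B$ and
\[
B^{(m+1)}=\{\alpha\in B^{(m)}:\text{every set }N(\alpha,g,h)
\text{ meets }B^{(m)}\}.
\]
By induction on $m$, using \ref{X}(2):
\begin{enumerate}
\item[$(*)$] $B^{(m)}\times\{m\}\subseteq\cl(B\times\{0\})$.
\end{enumerate}
Suppose that (B) fails. Then for every $\beta\in Z$ the set
$S_\beta=\{y\in S:(\beta,0)\notin O_y\}$ is non-empty. Let
$B_\beta=\{\alpha\in Z:S_\alpha=S_\beta\}$. For $y\in S_\beta$, the open set
$O_y$ misses $B_\beta\times\{0\}$ and includes some $L_n$. So
$B_\beta^{(n)}=\emptyset$ by $(*)$. Hence there is a unique $m_\beta<\omega$
such that
\[
\beta\in B_\beta^{(m_\beta)}\setminus B_\beta^{(m_\beta+1)}.
\]
Let $f(\beta)=(S_\beta,m_\beta)$, and let $\alpha$ be given by Theorem
\ref{bb}. Every $\beta$ with $f(\beta)=f(\alpha)$ belongs to
$B_\alpha^{(m_\alpha)}$, so every $N(\alpha,g,h)$ meets this set. Thus
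$\alpha\in B_\alpha^{(m_\alpha+1)}$, a contradiction.
\end{proof}

\begin{claim}\label{prod}
$X_\lambda\times Y$ is not normal when:
\begin{enumerate}
\item[(a)] $Y$ is a $T_1$ space, and $\lambda$ does not inject into
$\cP(Y)\times\omega$;
\item[(b)] some $y_*\in Y$ has a sequence $\langle V_n:n<\omega\rangle$ of open
neighborhoods whose intersection is not a neighborhood of $y_*$.
\end{enumerate}
\end{claim}

\begin{proof}
We may assume that the $V_n$ decrease. Let $S=Y\setminus\bigcap_nV_n$, so
$y_*\in\cl(S)$. Put
\[
F_0=\bigcup_nL_n\times(Y\setminus V_n),\qquad F_1=X_\lambda\times\{y_*\}.
\]
These sets are disjoint and closed; the complement of $F_0$ is
$\bigcup_nL_{\le n}\times V_n$.

Let $O\supseteq F_0$ be open. For $y\in S$ the section
$O_y=\{x:(x,y)\in O\}$ is open and includes some level. By \ref{common} there
is $x$ with $\{x\}\times S\subseteq O$. Then $(x,y_*)\in F_1\cap\cl(O)$. So
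$F_0$ and $F_1$ have no disjoint neighborhoods.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\lambda_0=\omega_1$ and $X=X_\lambda$. Clause (a) is \ref{normal}. The set
$\cP(\mathbb R)\times\omega$ injects into $\cP(\cP(\omega))$, so $\lambda$ does
not inject into it. Hence clause (c) follows from \ref{prod}.

For clause (b), let $\cU$ be an open cover refining
$\{L_{\le n}:n<\omega\}$. Let $O_n$ be the union of the members of $\cU$ which
meet $L_n$. By \ref{common} some $x$ belongs to every $O_n$. Each member of
$\cU$ meets only finitely many levels, so $x$ belongs to infinitely many
members of $\cU$.
\end{proof}

\subsection{Morita's first conjecture}\

It remains to treat the spaces $Y$ for which \ref{prod}(b) fails.

\begin{claim}\label{bing}
If (A) then (B), where:
\begin{enumerate}
\item[(A)] (a) $Y$ is a $T_1$ space and $y_*\in Y$ is not isolated;
\item[] (b) the intersection of any $\omega$-sequence of open neighborhoods of
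$y_*$ is a neighborhood of $y_*$;
\item[(B)] $X\times Y$ is not normal for some effectively $T_5$ space $X$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $I=Y\setminus\{y_*\}$, and let $X$ be the set of all functions from
$\cP(I)$ to $2$. For $y\in I$ define $\varphi_y\in X$ by $\varphi_y(A)=1$ iff
$y\in A$. For finite $g\subseteq\cP(I)$ let
\[
[y,g]=\{\varphi\in X:\varphi\rest g=\varphi_y\rest g\}.
\]
Call $U\subseteq X$ open when for every $y$ with $\varphi_y\in U$ some $[y,g]$
is included in $U$. This topology is finer than the product topology, so it
is $T_1$ and the sets $[y,g]$ are open. All points other than the $\varphi_y$
are isolated.
\begin{enumerate}
\item[$(*)_1$] $X$ is effectively $T_5$.
\end{enumerate}
[Why? Given separated $H_0,H_1$, let $A=\{y:\varphi_y\in H_1\}$ and
\[
U_\ell=H_\ell\cup\bigl(\{\varphi:\varphi(A)=\ell\}\setminus
\cl(H_{1-\ell})\bigr).
\]
These two sets are disjoint. Each is open, since its second term is open and
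contains every $\varphi_y\in H_\ell$.]

Let $F_0=\{(\varphi_y,y):y\in I\}$ and $F_1=X\times\{y_*\}$. The set
$[y,\{\{y\}\}]$ contains no $\varphi_z$ with $z\ne y$. So every point of
$X\times Y$ has a neighborhood containing at most one point of $F_0$. Hence
$F_0,F_1$ are disjoint closed sets. Toward a contradiction, let
$O_0\supseteq F_0$ and $O_1\supseteq F_1$ be disjoint open sets.

For every $y\in I$ there are a finite $g$ and an open $V\ni y_*$ such that
\begin{enumerate}
\item[$\boxplus_{y,g,V}$] $[y,g]\times\{y\}\subseteq O_0$ and
$[y,g]\times V\subseteq O_1$.
\end{enumerate}
Let $I_k$ be the set of $y\in I$ for which this holds for some $g,V$ with
$|g|=k$.
\begin{enumerate}
\item[$(*)_2$] For some $k<\omega$ we have $y_*\in\cl(I_k)$.
\end{enumerate}
[Why? Otherwise the sets $Y\setminus\cl(I_k)$ are open neighborhoods of $y_*$
with intersection $\{y_*\}$, contrary to (A).]

Fix such a $k$. For $j=0,\dots,2^k$ in turn, choose
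$y_j\in I_k\cap\bigcap_{i<j}V_i$, and then $g_j,V_j$ with $|g_j|=k$ satisfying
$\boxplus_{y_j,g_j,V_j}$. These are finitely many choices. If $i<j$ and
$\varphi\in[y_i,g_i]\cap[y_j,g_j]$, then $(\varphi,y_j)\in O_0\cap O_1$. So the
$2^k+1$ sets $[y_j,g_j]$ are pairwise disjoint.

Let $g=\bigcup_jg_j$. For each $j$, exactly $2^{|g|-k}$ of the $2^{|g|}$
functions from $g$ to $2$ agree with $\varphi_{y_j}$ on $g_j$. So one function
does this for two values of $j$. Extending it by zero to $\cP(I)$ gives a
point in two of the sets $[y_j,g_j]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $Y$ is discrete and $X$ is effectively $T_5$. To separate two
disjoint closed subsets of $X\times Y$, apply the function from \ref{z1}(2) in
each of the open sets $X\times\{y\}$, and take unions.

Suppose now that $y_*\in Y$ is not isolated. If \ref{bing}(A)(b) holds, use
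\ref{bing}. Otherwise \ref{prod}(b) holds. In Hypothesis \ref{lam} take
$\lambda_0=\max\{\omega_1,\Theta(\cP(Y)\times\omega)\}$. Then $X_\lambda$ is
effectively $T_5$ by \ref{normal}, and $X_\lambda\times Y$ is not normal by
\ref{prod}.
\end{proof}

\end{document}
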